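\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Risk}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\poly}{\mathrm{poly}}
\allowdisplaybreaks

\begin{document}

\title{Large-Margin Classification under Arbitrary Noise:\\ Improved Approximation Ratios and an Application to Malicious Contamination}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider distribution-free agnostic learning of halfspaces with margin $\gamma$. The hinge loss attains the approximation ratio $O(1/\gamma)$. Published methods improve this ratio by a factor $K$ in time exponential in $K$, and no efficient method based on a predetermined kernel gains more than a power of $\log(1/\gamma)$. We show that time quasi-polynomial in $K$ suffices for all $K\leq\exp(c\log^{1/4}(1/\gamma))$. In particular, the ratio $\gamma^{-1}\exp(-\log^{1/8}(1/\gamma))$ is attainable in polynomial time. The algorithm descends a convex loss along features that are rebuilt from the reweighted sample in every round. It also tolerates malicious noise at a rate of order $\varepsilon\gamma\exp(\log^{1/8}(1/\gamma))$ when the target error is $\varepsilon$.
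\end{abstract}

\section{Introduction}

Linear rules with a margin underlie the perceptron, support vector machines, and much of the theory of binary classification. They are easy to learn when every observation respects the margin. Once a small fraction of the observations may violate it in an arbitrary way, the statistical problem remains easy, but the guarantees of efficient algorithms deteriorate sharply.

To state the problem, let $(X,Y)$ have an arbitrary distribution on $\X\times\{-1,1\}$, where $\X$ is the Euclidean unit ball of $\R^d$. The benchmark is the smallest probability of a margin violation,
\begin{equation}\label{eq:benchmark}
	\Risk^*_\gamma=\inf_{\|w\|\leq 1}\Pr\left(Y\langle w,X\rangle<\gamma\right).
\end{equation}
A learner has \emph{approximation ratio} $\alpha$ if, given an i.i.d.\ sample and $\varepsilon>0$, it returns with high probability a classifier whose error is at most $\alpha\Risk^*_\gamma+\varepsilon$. The classifier need not be linear. The learner is efficient if its running time is polynomial in $d$, $1/\gamma$, and $1/\varepsilon$.

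Minimizing the hinge loss gives $\alpha=O(1/\gamma)$, and no convex loss does better over linear rules; see \cite{long2011} and \cite{bendavid2012}. At the other extreme, \cite{sss2011} obtain $\alpha=1$ in time exponential in $1/\gamma$. \cite{birnbaum2012} ask what can be achieved in between. Writing $\alpha=1/(K\gamma)$, their algorithm takes time $\exp(\tilde O(K))$, up to polynomial factors, as summarized by \cite{dkm2019}. The best published ratio for an efficient learner, due to \cite{long2011} and \cite{birnbaum2012}, is of order $\gamma^{-1}/\sqrt{\log(1/\gamma)}$.\footnote{\cite{daniely2015} quotes these results with $\log(1/\gamma)$ in place of its square root. The difference does not affect any comparison made here.} \cite{dls2014} prove that no efficient learner based on a predetermined kernel and a convex loss can go below $\gamma^{-1}/\poly(\log(1/\gamma))$. Their theorem leaves open whether this limit, and the exponential price of $K$, belong to the problem or only to the method.

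In this paper, we show that the price of $K$ can be reduced to $\exp(O(\log^8K))$ throughout the range $K\leq\exp(c\log^{1/4}(1/\gamma))$. Consequently, there is an efficient learner with
\begin{equation}\label{eq:ratio}
	\alpha=\frac1\gamma\exp\left(-\log^{1/8}(1/\gamma)\right)
\end{equation}
for all sufficiently small $\gamma$. No condition is placed on the distribution of $X$ or on the labels. The same algorithm improves the trade-off for polynomial savings. For small fixed $\beta>0$, it attains the ratio $\gamma^{-(1-\beta)}$ in time $\exp(\gamma^{-O(\beta^{4/3})})$, compared with $\exp(\tilde O(\gamma^{-\beta}))$.

The algorithm is short to describe. In each round, it weights the observations by the slope of a convex loss at the current fit. From the weighted covariates it builds a list of subsets of $\X$, called cells. It then takes a gradient step with a linear function restricted to the best cell. The work lies in proving that a useful cell exists. Noisy observations are harmful only where the unknown score $|\langle w,x\rangle|$ is large. We construct a \emph{mask}: a signed combination of cells that vanishes on almost all of these observations, equals one on most of the data, and is bounded by one on almost all of the remaining harmful noise.

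Our results relate to three lines of work. First, they complement the known lower bounds. \cite{daniely2016} rules out efficient ratios of the form $2^{\log^{1-\upsilon}(1/\gamma)}$, $\upsilon>0$, under an assumption on refuting random XOR formulas, and unconditionally for statistical query algorithms. \cite{dkm2019} give algorithms and hardness results for learners that must output a halfspace. The bound of \cite{dls2014} does not apply to our learner because its features depend on the data. Much better ratios are available for structured marginals; see \cite{klivans2009} and \cite{awasthi2017}. Recent algorithms for related problems likewise assume Gaussian or log-concave covariates, as in \cite{tikhonov2026} and \cite{zheng2026}, or noiseless labels, as in \cite{alman2026} and \cite{patel2026}.

Second, we contribute to learning with malicious noise, a model due to \cite{valiant1985} and studied by \cite{kearns1993}. \cite{servedio2003} tolerates a noise rate of order $\varepsilon\gamma$ by smooth boosting, and \cite{long2011} reach $\varepsilon\gamma\sqrt{\log(1/\gamma)}$ by boosting a more robust weak learner. We follow the same division into a weak learner and a booster. Our booster is standard; see \cite{domingo2000}, \cite{mason2000}, and \cite{servedio2003}. The weak learner is new, although its preliminary rescaling by second moments has precedents in \cite{blum1998} and \cite{klivans2009}.

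Lastly, the mask draws on two classical ideas. Subsampling at geometric rates goes back to \cite{vv1986} and yields the probabilistic polynomials for disjunctions of \cite{beigel1991}, \cite{tarui1993}, and \cite{aspnes1994}. These polynomials can be very large where they fail, a difficulty that \cite{braverman2010} resolves by other means for the uniform distribution on the cube. Under an arbitrary distribution, we control their size by pruning an inclusion--exclusion formula in the manner of the broken circuit theorem of \cite{whitney1932}. The rule that decides what to prune, and its analysis, are the main technical contribution.

Section~\ref{sec:setting} fixes the notation and explains where the ratio $1/\gamma$ comes from. Section~\ref{sec:masking} constructs the cells and states the masking theorem. Section~\ref{sec:risk} presents the learner, its risk bounds, and the application to malicious noise, and Section~\ref{sec:conclusions} concludes. All proofs are collected in the Appendix.

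\section{Large-margin decisions}\label{sec:setting}

For $f:\X\to\R$, let $\Risk(f)=\Pr(\sign(f(X))\ne Y)$, with $\sign(0)=1$. Logarithms are natural, and the constants in $O(\cdot)$ and $\poly(\cdot)$ are absolute. Running times count arithmetic operations, comparisons, and random draws. Using a weak inequality in (\ref{eq:benchmark}) only increases the benchmark, and an intercept can be absorbed into an extra coordinate at the cost of a constant factor in $\gamma$.

\subsection{Two examples}

Our results cover two descriptions of noise.

\begin{example}[Agnostic learning]\label{ex:agnostic}
	The learner observes $m$ independent copies of $(X,Y)$. The noise consists of the observations that violate the margin of a best vector $w$. Their covariates and labels are unrestricted.
\end{example}

\begin{example}[Contaminated samples]\label{ex:contamination}
	An adversary inspects $m$ independent copies of $(X,Y)$ and replaces at most $\nu m$ of them by arbitrary points of $\X\times\{-1,1\}$. The learner sees only the result and then uses its own fresh randomness. We call such a sample \emph{$\nu$-contaminated}. This is a fixed-budget form of the nasty noise of \cite{bshouty2002}, and $\nu=0$ gives Example~\ref{ex:agnostic}.
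\end{example}

\subsection{The averaging bound}

Let $\mu$ be a finitely supported probability measure on $\X\times\{-1,1\}$. In the algorithm, it will be a reweighted sample. We identify a subset $G$ of $\X$ with the event $\{X\in G\}$.

\begin{proposition}\label{prop:average}
	If $\|w\|\leq 1$ and $\mu(Y\langle w,X\rangle<\gamma)\leq\eta$, then
	\begin{equation*}
		\|\E_\mu[YX]\|\geq\E_\mu|\langle w,X\rangle|-2\eta.
	\end{equation*}
\end{proposition}

The right side is at least $\gamma(1-\eta)-2\eta$. Hence a linear function is correlated with the label as long as $\eta$ is a small multiple of $\gamma$, and boosting turns this into the ratio $O(1/\gamma)$. To save a factor $K$, we must find a correlated function when $\eta=K\gamma$. Noisy points with scores well below $1/K$ still contribute less than $\gamma$, so it is enough to remove those with larger scores. Proposition~\ref{prop:average} also shows that we may assume $\E_\mu|\langle w,X\rangle|\leq3\eta$, in which case large scores are rare.

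\section{Masking}\label{sec:masking}

Throughout this section, $\mu$ is as above and $\eta=K\gamma\leq1$. Conditional probabilities given $\mu$-null sets are defined to be zero.

\subsection{Covering the large scores}

We first build a family of small sets, without using $w$, such that a few of them cover the large scores. Put
\begin{equation*}
	\Sigma=\E_\mu[XX^\top],\qquad\Psi=(I_d+\Sigma/\eta)^{-1}.
\end{equation*}
For an integer $T\geq512$, the \emph{random cover at scale $T$} is obtained in three steps.
\begin{enumerate}
	\item Draw $n=\lceil T^4/\eta\rceil$ independent covariate vectors $z_1,\dots,z_n$ from $\mu$, and form the raw sets $\{x\in\X:\ |x^\top\Psi z_a|\geq1/(8T^2)\}$, $a=1,\dots,n$.
	\item Call a point of $\X$ crowded if it lies in more than $T^{12}$ raw sets. Remove all crowded points from every set.
	\item Discard each resulting set whose $\mu$-measure is below $\eta/T^8$.
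\end{enumerate}
Families of sets are always indexed, so repetitions are counted.

\begin{proposition}\label{prop:cover}
	In the random cover at scale $T$, each point of $\X$ lies in at most $T^{12}$ sets, and each set has measure between $\eta T^{-8}$ and $\eta T^5$. Fix $w$ with $\|w\|\leq1$ and $\E_\mu|\langle w,X\rangle|\leq3\eta$. With probability at least $1-15/T$, some subfamily of at most $T^6$ sets covers $\{x:|\langle w,x\rangle|\geq1/T\}$ except for a set of measure at most $\eta/T$.
\end{proposition}

Guessing this subfamily at a scale of order $K$ would take time exponential in a power of $K$. The masking theorem avoids the guess.

\subsection{Assumptions and main masking theorem}

The construction has two tuning parameters: the saving $K$ and the number of levels $h$.

\begin{assumption}\label{as:tuning}
	$K\geq16$ and $h\geq1$ are integers such that $10^6h^3\log K\leq\log(1/\gamma)$.
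\end{assumption}

All other quantities are determined by $K$ and $h$:
\begin{equation}\label{eq:parameters}
	\begin{gathered}
		T_1=32K,\qquad\Lambda=T_1^{12},\qquad T_2=\Lambda^{13h^2},\qquad V=\Lambda^{160h^2},\qquad D=V^6,\\
		\lambda=\lceil\Lambda^{1/h}\rceil,\qquad L=\lceil2\log T_2\rceil,\qquad r=3\lambda L,\qquad\Gamma=\lambda h^6\log^2K.
	\end{gathered}
\end{equation}
Since $\Lambda\leq K^{27}$, we have $2\leq\lambda\leq2K^{27/h}$, and Assumption~\ref{as:tuning} implies
\begin{equation}\label{eq:sparse}
	D^{4h+1}\eta\leq1/4.
\end{equation}
The cost of the construction will be $e^{O(\Gamma)}$. The leading case is $h=\lceil\log K\rceil$, for which $\Gamma=O(\log^8K)$. We have not optimized any numerical constant.

We use two finite families of subsets of $\X$: the \emph{probes} $(A_a)_{a\in\mathcal A}$ and the \emph{guides} $(B_b)_{b\in\mathcal B}$.

\begin{assumption}\label{as:families}
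	(i) Every point of $\X$ lies in at most $\Lambda$ probes and at most $V$ guides; (ii) $\mu(A_a)\geq\eta/V$ for every $a\in\mathcal A$.
\end{assumption}

Write $S(x)=\{a:x\in A_a\}$ and $A_F=\bigcap_{a\in F}A_a$, with $A_\emptyset=\X$. For a guide $b$ and a probe $a$, define
\begin{equation}\label{eq:prediction}
	u_b(x)=\sum_{F\subset S(x),\ 1\leq|F|\leq2h}\mu(B_b\mid A_F),\qquad p_b(a)=\E_\mu[u_b(X)\mid A_a].
\end{equation}
The sum has at most $\Lambda^{2h}$ terms. For each level $s=0,\dots,h$, let $\Xi_s\subset\mathcal A$ contain each probe independently with probability $\min\{1,L\lambda^{-s}\}$. The probes \emph{predicted} by $b$ at level $s$ are
\begin{equation*}
	P_{b,s}=\left\{a\in\Xi_s:\ p_b(a)\geq D^{-4s-3}\right\}.
\end{equation*}
Say that a guide $b$ is \emph{near} $x$ if $\mu(B_b\mid A_F)\geq D^{-4h-1}$ for some $F\subset S(x)$ with $1\leq|F|\leq2h$. A \emph{basic cell at $x$} is a set of the form
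\begin{equation}\label{eq:cell}
	\Big\{x'\in\X:\ I\subset S(x')\ \text{ and }\ \Big|S(x')\cap\bigcup_{b\in\Theta}P_{b,s}\Big|\leq r\Big\},
\end{equation}
where $0\leq s\leq h$, the set $I\subset S(x)$ has at most $2h+r$ elements, and $\Theta$ consists of at most $2h$ guides near $x$. A \emph{cell} is an intersection of $2(h+1)$ basic cells at a common covariate vector $x$ in the support of $\mu$. Let $\mathcal G$ be the family of cells. It contains $\X$, and it is computed without reference to $w$ or to the labels.

\begin{theorem}\label{thm:mask}
	Let Assumptions~\ref{as:tuning} and \ref{as:families} hold. Fix an event $N$ with $\mu(N)\leq\eta$ and a list $\mathcal L\subset\mathcal B$ with $|\mathcal L|\leq V$ and $\sum_{b\in\mathcal L}\mu(B_b)\leq V\eta$. Put $U=\bigcup_{b\in\mathcal L}B_b$, and let $U_0$ be the union of the probes contained in $U$. With probability at least $3/4$ over $\Xi_0,\dots,\Xi_h$, there are a function $W:\X\to\R$ and an event $Z$ with $\mu(Z)\leq2\eta/T_2$ such that
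	\begin{enumerate}
		\item[(i)] $\mu(W\ne1)\leq1/4$;
		\item[(ii)] $W^2\leq T_2/\Lambda$ everywhere;
		\item[(iii)] $W\in\{0,1\}$ on $(N\cap U)\setminus Z$, and $W=0$ on $(N\cap U_0)\setminus Z$;
		\item[(iv)] on the support of $\mu$, $W^2$ is a sum of at most $e^{O(\Gamma)}$ terms $\pm\one_G$ with $G\in\mathcal G$.
	\end{enumerate}
\end{theorem}

The important feature of Theorem~\ref{thm:mask} is that the measure of $Z$ is small even after multiplication by the largest value of $W^2$. The mask is a product of $h+1$ factors. Factor $s$ tests whether $x$ lies in a sampled probe within which $U$ has density at least $D^{-4s}$. We expand this test by inclusion--exclusion, but leave unexpanded the probes predicted by a suitable guide. Outside a negligible set, each unpredicted probe multiplies the conditional density of $U$ by more than $D^2$. A density cannot exceed one, so the expansion ends after $2h$ steps. The size of $W$ is therefore independent of $L$, while the probability that sampling fails decays exponentially in $L$.

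\subsection{A weak learner}

We take the random cover at scale $T_1$ as the probes. The guides consist of these same sets together with an independent random cover at scale $T_2$. The first cover locates the scores that must be removed. The second locates the smaller scores on which large values of $W$ could do harm. We call the resulting construction of $\mathcal G$ the \emph{cell procedure}.

\begin{theorem}\label{thm:weak}
	Let Assumption~\ref{as:tuning} hold, and let $\mu$ be supported on at most $m$ points. The cell procedure lists $\mathcal G$ in time $\poly(m,d,1/\gamma)e^{O(\Gamma)}$. If some $w$ with $\|w\|\leq1$ satisfies $\mu(Y\langle w,X\rangle<\gamma)\leq K\gamma$, then with probability at least $1/2$
	\begin{equation*}
		\max_{G\in\mathcal G}\left\|\E_\mu[YX\one_G(X)]\right\|\geq\rho:=\gamma e^{-C_0\Gamma},
	\end{equation*}
	where $C_0>0$ is an absolute constant.
\end{theorem}

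The mask depends on $w$ and appears only in the proof. The algorithm simply examines all cells.

\section{Risk bounds}\label{sec:risk}

\subsection{Reweighting by a convex loss}

Let $(X_i,Y_i)_{i=1}^m$ be the observed sample. We use the smoothed hinge function and its empirical risk,
\begin{equation*}
	\phi(z)=\int_{-\infty}^z\min\{1,(1+t)_+\}\,\mathrm{d}t,\qquad\widehat\Risk_\phi(f)=\frac1m\sum_{i=1}^m\phi(-Y_if(X_i)).
\end{equation*}
Given $\varepsilon,\delta\in(0,1)$, put $\tau=\lceil(\varepsilon\rho)^{-2}\rceil$ and $f_0=0$. Round $t=0,\dots,\tau-1$ has three steps.
\begin{enumerate}
	\item Compute the weights $\omega_i=\phi'(-Y_if_t(X_i))\in[0,1]$ and their mean $\bar\omega_t$. If $\bar\omega_t=0$, return $f_t$. Otherwise, let $\mu_t$ give observation $i$ the mass $\omega_i/(m\bar\omega_t)$.
	\item Run the cell procedure on $\mu_t$ independently $\lceil\log_2(\tau/\delta)\rceil$ times. Among all cells obtained, select $G_t$ to maximize the norm of $v_G=\frac1m\sum_{i=1}^m\omega_iY_iX_i\one_G(X_i)$.
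	\item Set $f_{t+1}(x)=f_t(x)+\langle v_{G_t},x\rangle\one_{G_t}(x)$.
\end{enumerate}
The output $\hat f$ is an iterate $f_t$, $t<\tau$, with the smallest $\bar\omega_t$. Let $\widehat\Risk$ and $\widehat\Risk^*_\gamma$ denote the counterparts of $\Risk$ and $\Risk^*_\gamma$ under the empirical distribution of the observed sample.

\begin{proposition}\label{prop:boost}
	Under Assumption~\ref{as:tuning}, for every fixed sample, with probability at least $1-\delta$
	\begin{equation*}
		\widehat\Risk(\hat f)\leq\max\left\{\frac{\widehat\Risk^*_\gamma}{K\gamma},\ \varepsilon\right\}.
	\end{equation*}
\end{proposition}

Although the cells depend on the sample, they belong to a fixed class of controlled complexity. This yields the main result.

\begin{theorem}\label{thm:main}
	Let Assumption~\ref{as:tuning} hold, and let $\varepsilon,\delta\in(0,1/3)$. There is a sample size
	\begin{equation}\label{eq:cost}
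		m=\poly\left(d,\frac1\gamma,\frac1\varepsilon,\log\frac1\delta\right)\exp\left(O\left(K^{27/h}h^6\log^2K\right)\right)
	\end{equation}
	such that, for every distribution of $(X,Y)$, every $\nu\geq0$, and every adversary producing a $\nu$-contaminated sample of size $m$, with probability at least $1-3\delta$
	\begin{equation*}
		\Risk(\hat f)\leq\frac{\Risk^*_\gamma+2\nu}{K\gamma}+3\varepsilon.
	\end{equation*}
	The time needed to compute $\hat f$, and to evaluate it at a point, obeys a bound of the form (\ref{eq:cost}).
\end{theorem}

The learner does not need to know $\Risk^*_\gamma$ or $\nu$.

\subsection{Polynomial time and other trade-offs}

Three choices of $K$ and $h$ are of particular interest. For brevity, we fix the confidence level.

\begin{theorem}\label{thm:tradeoffs}
	There are absolute constants $c,C>0$ such that, for all sufficiently small $\gamma$, the following are attainable without any distributional assumption:
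	\begin{enumerate}
		\item[(i)] the ratio $\gamma^{-1}\exp(-\log^{1/8}(1/\gamma))$ in time $\poly(d,1/\gamma,1/\varepsilon)$;
		\item[(ii)] the ratio $1/(K\gamma)$ in time $\poly(d,1/\gamma,1/\varepsilon)\exp(C\log^8K)$, for every integer $K$ with $16\leq K\leq\exp(c\log^{1/4}(1/\gamma))$;
		\item[(iii)] the ratio $\gamma^{-(1-\beta)}$ in time $\poly(d,1/\varepsilon)\exp(\gamma^{-C\beta^{4/3}})$, for every fixed $\beta\in(0,10^{-7}]$, where the threshold on $\gamma$ may depend on $\beta$.
	\end{enumerate}
\end{theorem}

Part (i) is the ratio announced in (\ref{eq:ratio}). At the upper end of the range in (ii), the saving is $\exp(\Omega(\log^{1/4}(1/\gamma)))$ and the time is $\poly(d,1/\varepsilon)\exp(O(\log^2(1/\gamma)))$. Part (iii) improves on the time $\exp(\tilde O(\gamma^{-\beta}))$ for every sufficiently small $\beta$.

\subsection{Malicious noise}

In the malicious noise model, the clean distribution satisfies $\Risk^*_\gamma=0$, and each observation is independently handed to the adversary with probability at most $\nu_0$. Take $\nu_0=\varepsilon K\gamma$. By Hoeffding's inequality, a sample of size $m\geq\log(1/\delta)/\nu_0^2$ is $2\nu_0$-contaminated with probability at least $1-\delta$. Theorem~\ref{thm:main} then gives $\Risk(\hat f)\leq7\varepsilon$ with probability at least $1-4\delta$. With the parameters of Theorem~\ref{thm:tradeoffs}(i), and after rescaling $\varepsilon$, we obtain a polynomial-time learner with error $\varepsilon$ that tolerates malicious noise at the rate
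\begin{equation*}
	\Omega\left(\varepsilon\gamma\exp\left(\log^{1/8}(1/\gamma)\right)\right).
\end{equation*}
The corresponding rate in \cite{long2011} is $\Theta(\varepsilon\gamma\sqrt{\log(1/\gamma)})$.

\section{Conclusions}\label{sec:conclusions}

The limit on the approximation ratio of kernel methods is not a limit on efficient learning. When the features are rebuilt from the reweighted data, descent on a convex loss saves a factor $K$ over the hinge loss at a cost that is quasi-polynomial in $K$, over a range that includes $K=\exp(\log^{1/8}(1/\gamma))$.

We have not determined the optimal efficient ratio. In particular, Theorem~\ref{thm:tradeoffs} does not attain $\gamma^{-(1-\beta)}$ in polynomial time for any fixed $\beta>0$, and a wide gap remains to the lower bound of \cite{daniely2016}. The results are asymptotic, and the constants in (\ref{eq:parameters}) are far too large for practical use. The proof also relies on the margin to guarantee that some signal survives the mask, so it does not cover halfspaces without a margin.

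\newpage
\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\begin{center}
	{\LARGE\textbf{APPENDIX}}
\end{center}

The proofs follow the order of the statements. An auxiliary uniform convergence lemma comes last.

\begin{proof}[Proof of Proposition~\ref{prop:average}]
	Put $M=\langle w,X\rangle$, so that $|M|\leq1$. Where the margin is respected, $YM=|M|$. Elsewhere, $YM\geq|M|-2$. Hence $\|\E_\mu[YX]\|\geq\E_\mu[YM]\geq\E_\mu|M|-2\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
	The multiplicity bound and the lower bound on the measures hold by construction. Call $x,x'\in\X$ adjacent if $|x^\top\Psi x'|\geq1/(8T^2)$. We have $\Psi\preceq I_d$ and $\Psi\Sigma\Psi\preceq\eta I_d$. By Markov's inequality, for every $x\in\X$,
	\begin{equation}\label{eq:adjacent}
		\mu(X\text{ is adjacent to }x)\leq64T^4\,x^\top\Psi\Sigma\Psi x\leq64T^4\eta.
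	\end{equation}
	This gives the upper bound $\eta T^5$ on the measures.

	Put $E=\{x:|\langle w,x\rangle|\geq1/T\}$, so that $\mu(E)\leq3\eta T$. We claim that a sequence $x_1,\dots,x_k\in E$ of pairwise nonadjacent points has $k\leq8T^2$. Indeed,
	\begin{equation*}
		w^\top\Psi^{-1}w=\|w\|^2+\E_\mu\langle w,X\rangle^2/\eta\leq4.
	\end{equation*}
	With $v=\sum_{i=1}^k\sign(\langle w,x_i\rangle)x_i$, the Cauchy--Schwarz inequality gives
	\begin{equation*}
		\frac{k^2}{T^2}\leq\langle w,v\rangle^2\leq4v^\top\Psi v\leq4k+\frac{k^2}{2T^2},
	\end{equation*}
	which proves the claim.

	Let $\mathcal L_T=\{a:z_a\in E\}$. Since $n\leq2T^4/\eta$, we have $\E|\mathcal L_T|\leq6T^5$. The required subfamily consists of the sets indexed by $\mathcal L_T$ that survive step 3. A point of $E$ can be left uncovered in three ways.

	First, it may be adjacent to no $z_a$ with $a\in\mathcal L_T$. Among $n+1$ independent draws from $\mu$, consider those that lie in $E$ and are adjacent to no other draw in $E$. By the claim, there are at most $8T^2$ of them. By exchangeability, the last draw is one of them with probability at most $8T^2/(n+1)$. The expected measure of points of the first kind is therefore at most $8\eta/T^2$.

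	Second, it may be crowded. By (\ref{eq:adjacent}), a fixed point lies in at most $128T^8$ raw sets in expectation, so it is crowded with probability at most $128/T^4$. The expected measure of crowded points in $E$ is at most $384\eta/T^3$.

	Third, it may lie in a discarded set indexed by $\mathcal L_T$. The expected total measure of these sets is at most $6T^5\eta/T^8=6\eta/T^3$.

	Since $T\geq512$, the three bounds sum to at most $9\eta/T^2$. By Markov's inequality, the uncovered measure exceeds $\eta/T$ with probability at most $9/T$, and $|\mathcal L_T|$ exceeds $T^6$ with probability at most $6/T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mask}]
	If $\mathcal L$ is empty, take $W=1$ and $Z=\emptyset$. Otherwise, for $F\subset\mathcal A$ put $\pi(F)=\mu(U\mid A_F)$, and write $\pi(a)$ for $\pi(\{a\})$. Choose $b(F)\in\mathcal L$ to maximize $\mu(B_b\mid A_F)$. Then
	\begin{equation}\label{eq:best}
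		\pi(F)\leq V\mu(B_{b(F)}\mid A_F).
	\end{equation}
	Assumption~\ref{as:families}(i) gives
	\begin{equation}\label{eq:mass_pi}
		\sum_{a\in\mathcal A}\mu(A_a)\pi(a)=\sum_{a\in\mathcal A}\mu(U\cap A_a)\leq\Lambda V\eta.
	\end{equation}
	It also gives $\E_\mu u_b=\sum_{1\leq|F|\leq2h}\mu(B_b\cap A_F)\leq\Lambda^{2h}\mu(B_b)$, and hence
	\begin{equation}\label{eq:mass_p}
		\sum_{b\in\mathcal L}\sum_{a\in\mathcal A}\mu(A_a)p_b(a)\leq\Lambda\sum_{b\in\mathcal L}\E_\mu u_b\leq\Lambda^{2h+1}V\eta\leq V^2\eta.
	\end{equation}

	\emph{Step 1: two exceptional sets.} Let $Z_1$ consist of the $x\in U$ for which $p_b(a)>D\pi(a)$ for some $a\in S(x)$ and $b\in\mathcal L$. By the union bound and (\ref{eq:mass_p}),
	\begin{equation*}
		\mu(Z_1)\leq\sum_{b\in\mathcal L}\ \sum_{a:\,p_b(a)>D\pi(a)}\mu(A_a)\pi(a)\leq V^2\eta/D\leq\eta/V^2.
	\end{equation*}
	Call a pair $(F,a)$ with $1\leq|F|\leq2h$ \emph{bad} if
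	\begin{equation}\label{eq:bad}
		\pi(F\cup\{a\})\leq D^2\pi(F)\qquad\text{and}\qquad p_{b(F)}(a)<D^{-3}\pi(a).
	\end{equation}
	Let $Z_2$ be the union of the sets $U\cap A_F\cap A_a$ over bad pairs. Then
	\begin{align*}
		\mu(Z_2)&\leq\sum_{(F,a)\text{ bad}}\mu(A_F\cap A_a)\,\pi(F\cup\{a\})\\
		&\leq D^2V\sum_{b\in\mathcal L}\ \sum_{a:\,p_b(a)<D^{-3}\pi(a)}\ \sum_{1\leq|F|\leq2h}\mu(A_F\cap A_a)\,\mu(B_b\mid A_F)\\
		&=D^2V\sum_{b\in\mathcal L}\ \sum_{a:\,p_b(a)<D^{-3}\pi(a)}\mu(A_a)p_b(a)\\
		&\leq D^{-1}V|\mathcal L|\,\Lambda V\eta\leq\eta/V^2.
	\end{align*}
	The second line uses (\ref{eq:best}) and (\ref{eq:bad}), after grouping the pairs by $b(F)$. The third is the definition (\ref{eq:prediction}), and the fourth uses (\ref{eq:mass_pi}).

	\emph{Step 2: an inclusion--exclusion formula.} For $s=0,\dots,h+1$, put
	\begin{equation*}
		H_s=\{a\in\mathcal A:\ \pi(a)\geq D^{-4s}\}.
	\end{equation*}
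	These sets increase with $s$. For $J\subset\mathcal A$, let $\chi_J(x)=\one\{S(x)\cap J=\emptyset\}$. Fix a total order on $\mathcal A$ and write $J_{>a}=\{a'\in J:a'>a\}$. A nonempty set $S(x)\cap J$ has exactly one largest element, so
	\begin{equation}\label{eq:last}
		\chi_J=1-\sum_{a\in J}\one_{A_a}\chi_{J_{>a}}.
	\end{equation}

	Fix $s\in\{0,\dots,h\}$. We define a finite rooted tree whose nodes are subsets $F$ of $\mathcal A$. Each node carries a set $J(F)$ of probes still to be expanded and a set $Q(F)$ of probes left unexpanded. The root is $\emptyset$, with $J(\emptyset)=H_s\cap\Xi_s$ and $Q(\emptyset)=\emptyset$. The children of $F$ are the sets $F'=F\cup\{a\}$ with $a\in J(F)$, and
	\begin{equation*}
		J(F')=J(F)_{>a}\setminus P_{b(F'),s},\qquad Q(F')=Q(F)\cup\left(J(F)_{>a}\cap P_{b(F'),s}\right).
	\end{equation*}
	Elements are added in increasing order, so no subset occurs twice in the tree. Put $e_F=\one_{A_F}\chi_{Q(F)}$. Multiplying (\ref{eq:last}) for $J=J(F)$ by $e_F$ gives
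	\begin{equation*}
		e_F\chi_{J(F)}=e_F-\sum_{F'\text{ child of }F}e_{F'}\chi_{J(F')}.
	\end{equation*}
	Iterating from the root, we obtain the identity
	\begin{equation}\label{eq:expansion}
		\chi_{H_s\cap\Xi_s}=\sum_{F\text{ node}}(-1)^{|F|}e_F.
	\end{equation}

	\emph{Step 3: the mask, and parts (i) and (ii).} For a node $F$ with $k$ elements, let $F_1\subset\dots\subset F_k=F$ be the nonempty nodes on its path from the root. Call $F$ \emph{rising} if $\pi(F_{i+1})>D^2\pi(F_i)$ for all $1\leq i<k$. The root and its children are rising. Since $\pi(F_1)\geq D^{-4h}$ and $\pi\leq1$, every rising node satisfies
	\begin{equation}\label{eq:rising}
		|F|\leq2h\qquad\text{and}\qquad\pi(F_i)\geq D^{-4h}\quad\text{for }1\leq i\leq|F|.
	\end{equation}
	Put $\Theta(F)=\{b(F_1),\dots,b(F_k)\}$, which is empty at the root, and define
	\begin{equation*}
		g_F(x)=\one\Big\{\Big|S(x)\cap\bigcup_{b\in\Theta(F)}P_{b,s}\Big|\leq r\Big\},\qquad W_s=\sum_{F\text{ rising}}(-1)^{|F|}e_Fg_F.
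	\end{equation*}
	The mask is $W=\prod_{s=0}^hW_s$.

	Only nodes $F\subset S(x)$ contribute to $W_s(x)$. By (\ref{eq:rising}), $|W_s|\leq1+\Lambda^{2h}\leq\Lambda^{3h}$. Hence $W^2\leq\Lambda^{12h^2}\leq T_2/\Lambda$, which is (ii).

	If $S(x)\cap H_h=\emptyset$, then only the root contributes at each level, and $W(x)=1$. By (\ref{eq:mass_pi}) and (\ref{eq:sparse}),
	\begin{equation}\label{eq:hot}
		\sum_{a\in H_h}\mu(A_a)\leq D^{4h}\Lambda V\eta\leq1/4,
	\end{equation}
	which proves (i).

	\emph{Step 4: when a factor is exact.} We show that
	\begin{equation}\label{eq:exact}
		x\in U\setminus(Z_1\cup Z_2)\ \text{ and }\ |S(x)\cap H_{s+1}\cap\Xi_s|\leq r\quad\Longrightarrow\quad W_s(x)=\chi_{H_s\cap\Xi_s}(x).
	\end{equation}
	First, every node contained in $S(x)$ is rising. To see this by induction, let $F\subset S(x)$ be a nonempty rising node, and let $a\in J(F)\cap S(x)$. Then $a\in H_s\cap\Xi_s$ and $a\notin P_{b(F),s}$, so
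	\begin{equation*}
		p_{b(F)}(a)<D^{-4s-3}\leq D^{-3}\pi(a).
	\end{equation*}
	We have $|F|\leq2h$ by (\ref{eq:rising}), and the pair $(F,a)$ is not bad because $x\notin Z_2$. Thus $\pi(F\cup\{a\})>D^2\pi(F)$, and the child $F\cup\{a\}$ is rising.

	Second, if $b\in\mathcal L$ and $a\in S(x)\cap P_{b,s}$, then $x\notin Z_1$ implies $\pi(a)\geq p_b(a)/D\geq D^{-4(s+1)}$. Therefore
	\begin{equation*}
		S(x)\cap\bigcup_{b\in\mathcal L}P_{b,s}\subset S(x)\cap H_{s+1}\cap\Xi_s,
	\end{equation*}
	and $g_F(x)=1$ for every node $F$. These two facts show that $W_s(x)$ equals the right side of (\ref{eq:expansion}) at $x$, which proves (\ref{eq:exact}).

	\emph{Step 5: sampling, and part (iii).} Let $n_s(x)=|S(x)\cap H_s|$. These counts do not depend on $\Xi_0,\dots,\Xi_h$. Say that sampling succeeds at $x$ if, for every $s=0,\dots,h$,
	\begin{enumerate}
		\item[(a)] $n_s(x)\geq\lambda^s$ implies $S(x)\cap H_s\cap\Xi_s\ne\emptyset$;
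		\item[(b)] $n_{s+1}(x)<\lambda^{s+1}$ implies $|S(x)\cap H_{s+1}\cap\Xi_s|\leq r$.
	\end{enumerate}
	Condition (a) cannot fail if $L\geq\lambda^s$, and otherwise it fails with probability at most $(1-L\lambda^{-s})^{\lambda^s}\leq e^{-L}$. Under the premise of (b), the count in its conclusion is a binomial variable $\xi$ with mean at most $\lambda L$. Hence
	\begin{equation*}
		\Pr(\xi>r)\leq e^{-3\lambda L}\E e^\xi\leq e^{(e-4)\lambda L}\leq e^{-L}.
	\end{equation*}
	Let $Z_3$ be the part of $N$ on which sampling fails. Its expected measure is at most $2(h+1)\eta/T_2^2$. By Markov's inequality, $\mu(Z_3)\leq\eta/T_2$ with probability at least $1-2(h+1)/T_2\geq3/4$. In that case, $Z=Z_1\cup Z_2\cup Z_3$ has measure at most $2\eta/V^2+\eta/T_2\leq2\eta/T_2$.

	Consider a point of $(N\cap U)\setminus Z$ with covariate vector $x$. Note that $n_{h+1}(x)\leq\Lambda<\lambda^{h+1}$. If $n_s(x)\geq\lambda^s$ for some $s\in\{0,\dots,h\}$, take the largest such $s$. Then $n_{s+1}(x)<\lambda^{s+1}$, so (a), (b), and (\ref{eq:exact}) give $W_s(x)=0$, and thus $W(x)=0$. If there is no such $s$, then (b) and (\ref{eq:exact}) apply at every level, and $W(x)\in\{0,1\}$. A point of $U_0$ lies in a probe $A_a\subset U$, for which $\pi(a)=1$. It therefore has $n_0(x)\geq1$ and falls under the first case. This proves (iii).

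	\emph{Step 6: part (iv).} By (\ref{eq:hot}) and Assumption~\ref{as:families}(ii), $|H_h|\leq D^{4h}\Lambda V^2\leq D^{4h+1}$. For a rising node $F$ at level $s$, we have $Q(F)\subset H_h\cap\bigcup_{b\in\Theta(F)}P_{b,s}$. Thus $|S(x)\cap Q(F)|\leq r$ whenever $g_F(x)=1$, and ordinary inclusion--exclusion gives
	\begin{equation}\label{eq:terms}
		e_Fg_F=\sum_{E\subset Q(F),\ |E|\leq r}(-1)^{|E|}\one_{A_{F\cup E}}\,g_F.
	\end{equation}
	Suppose that a term in (\ref{eq:terms}) is nonzero at $x$. Then $F\cup E\subset S(x)$, and by (\ref{eq:best}) and (\ref{eq:rising}) every guide in $\Theta(F)$ is near $x$. The term is therefore plus or minus the indicator of a basic cell at $x$.

	Each $W_s$ is a sum of at most $(|H_h|+1)^{2h+r}$ such terms. Expand $W^2$ into products of $2(h+1)$ terms, and drop the products that vanish on the support of $\mu$. Each remaining product is $\pm\one_G$ with $G\in\mathcal G$. Since $r=O(\lambda h^2\log K)$ and $\log D=O(h^2\log K)$, the logarithm of the number of products is at most
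	\begin{equation*}
		2(h+1)(2h+r)\log(D^{4h+1}+1)=O(\lambda h^6\log^2K)=O(\Gamma).\qedhere
	\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
	Assumption~\ref{as:families} holds by Proposition~\ref{prop:cover}, because $T_1^{12}=\Lambda$, $T_1^{12}+T_2^{12}\leq V$, and $T_1^8\leq V$.

	We first bound the running time. There are $O(T_2^4/\eta)$ probes and guides. At most $m\Lambda^{2h}$ sets $F$ with $1\leq|F|\leq2h$ have $\mu(A_F)>0$, and they can be listed from the support points. The covers, the quantities in (\ref{eq:prediction}), and the sets $P_{b,s}$ can thus be computed within the stated time. For each $F$, we have $\sum_b\mu(B_b\mid A_F)\leq V$. Hence at most $\Lambda^{2h}VD^{4h+1}\leq D^{4h+2}$ guides are near any given point. The number of cells to be listed is at most
	\begin{equation*}
		m\left[(h+1)(\Lambda+1)^{2h+r}(D^{4h+2}+1)^{2h}\right]^{2(h+1)}\leq me^{O(\Gamma)}.
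	\end{equation*}

	Now put $M=\langle w,X\rangle$ and $N=\{YM<\gamma\}$. If $\E_\mu|M|>3\eta$, then Proposition~\ref{prop:average} gives $\|\E_\mu[YX]\|\geq\eta\geq\gamma$, and the cell $G=\X$ suffices. Assume therefore that $\E_\mu|M|\leq3\eta$. With probability at least $1-30/512$, Proposition~\ref{prop:cover} supplies covering subfamilies at both scales. Condition on such covers, and let $\mathcal L$ consist of the two subfamilies, regarded as guides. Then
	\begin{equation*}
		|\mathcal L|\leq T_1^6+T_2^6\leq V,\qquad\sum_{b\in\mathcal L}\mu(B_b)\leq(T_1^{11}+T_2^{11})\eta\leq V\eta.
	\end{equation*}
	The sets of the first subfamily are probes contained in $U$. Consequently,
	\begin{equation}\label{eq:uncovered}
		\mu(\{|M|\geq1/T_1\}\setminus U_0)\leq\eta/T_1,\qquad\mu(\{|M|\geq1/T_2\}\setminus U)\leq\eta/T_2.
	\end{equation}
	With overall probability at least $1-30/512-1/4>1/2$, Theorem~\ref{thm:mask} also provides $W$ and $Z$.

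	Outside $N$, we have $YMW^2\geq\gamma W^2$. Part (i) and $\eta\leq1/4$ imply that
	\begin{equation*}
		\E_\mu[YMW^2\one_{N^c}]\geq\gamma/2.
	\end{equation*}
	To bound $\E_\mu[|M|W^2\one_N]$, split $N$ into three parts.
	\begin{enumerate}
		\item The points with $|M|<1/T_2$ contribute at most $\eta/\Lambda$, by (ii).
		\item The points with $|M|\geq1/T_2$ that lie in $Z$ or outside $U$ have measure at most $3\eta/T_2$, by (\ref{eq:uncovered}). They contribute at most $3\eta/\Lambda$, by (ii).
		\item The remaining points lie in $(N\cap U)\setminus Z$, where $W^2\leq\one_{U_0^c}$ by (iii). Those with $|M|<1/T_1$ contribute at most $\eta/T_1$. By (\ref{eq:uncovered}), so do those with $|M|\geq1/T_1$.
	\end{enumerate}
	The total is at most $6\eta/T_1=3\gamma/16$. Therefore $\E_\mu[YMW^2]\geq\gamma/4$. By (iv), some $G\in\mathcal G$ satisfies
	\begin{equation*}
		\gamma e^{-C_0\Gamma}\leq\left|\E_\mu[YM\one_G]\right|=\left|\langle w,\E_\mu[YX\one_G]\rangle\right|\leq\left\|\E_\mu[YX\one_G]\right\|
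	\end{equation*}
	for a suitable absolute constant $C_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:boost}]
	A misclassified observation has $-Y_if_t(X_i)\geq0$ and hence weight one. Thus $\widehat\Risk(f_t)\leq\bar\omega_t$. Put $\theta=\max\{\widehat\Risk^*_\gamma/\eta,\varepsilon\}$. It is enough to show that $\bar\omega_t\leq\theta$ for some $t<\tau$.

	The empirical margin error takes finitely many values, so some $w$ attains $\widehat\Risk^*_\gamma$. In a round with $\bar\omega_t>\theta$, the bound $\omega_i\leq1$ gives
	\begin{equation*}
		\mu_t(Y\langle w,X\rangle<\gamma)\leq\widehat\Risk^*_\gamma/\bar\omega_t\leq\eta.
	\end{equation*}
	By Theorem~\ref{thm:weak}, conditionally on the earlier rounds, $\|v_{G_t}\|\geq\bar\omega_t\rho>\varepsilon\rho$ except with probability $\delta/\tau$. With probability at least $1-\delta$, this holds in all such rounds. Since $\phi'$ is $1$-Lipschitz and $\|X_i\|\leq1$,
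	\begin{equation*}
		\widehat\Risk_\phi(f_{t+1})\leq\widehat\Risk_\phi(f_t)-\|v_{G_t}\|^2+\frac1{2m}\sum_{i=1}^m\langle v_{G_t},X_i\rangle^2\leq\widehat\Risk_\phi(f_t)-\frac12\|v_{G_t}\|^2.
	\end{equation*}
	If all $\tau$ rounds had $\bar\omega_t>\theta$, the total decrease would exceed $\tau(\varepsilon\rho)^2/2\geq1/2$. This is impossible, because $\widehat\Risk_\phi(f_0)=1/2$ and $\phi\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Choose $m\geq\log(1/\delta)/(\varepsilon\eta)^2$ large enough for Lemma~\ref{lemma:uniform} below. Since $\tau=\lceil(\varepsilon\gamma)^{-2}e^{2C_0\Gamma}\rceil$ and $\lambda\leq2K^{27/h}$, a sample size of the form (\ref{eq:cost}) suffices. The time bounds follow from Theorem~\ref{thm:weak} and the number of rounds.

	Fix $w$ in the unit ball with $\Pr(Y\langle w,X\rangle<\gamma)\leq\Risk^*_\gamma+\varepsilon\eta$. By Hoeffding's inequality, with probability at least $1-\delta$ its margin error on the uncontaminated sample is at most $\Risk^*_\gamma+2\varepsilon\eta$. On the observed sample we then have $\widehat\Risk^*_\gamma\leq\Risk^*_\gamma+2\varepsilon\eta+\nu$. By Proposition~\ref{prop:boost}, except with a further probability $\delta$,
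	\begin{equation*}
		\widehat\Risk(\hat f)\leq(\Risk^*_\gamma+\nu)/\eta+2\varepsilon.
	\end{equation*}
	The error of $\hat f$ on the uncontaminated sample exceeds $\widehat\Risk(\hat f)$ by at most $\nu\leq\nu/\eta$. Lemma~\ref{lemma:uniform}, applied to the uncontaminated sample, adds at most $\varepsilon$ to the error and $\delta$ to the failure probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoffs}]
	We apply Theorem~\ref{thm:main} with $\nu=0$ and with $\varepsilon/3$ in place of $\varepsilon$.

	For (ii), take $h=\lceil\log K\rceil\leq2\log K$. Assumption~\ref{as:tuning} holds if $8\cdot10^6\log^4K\leq\log(1/\gamma)$, so $c=1/100$ is admissible. Moreover, $K^{27/h}h^6\log^2K=O(\log^8K)$.

	For (i), take $K=\lceil\exp(\log^{1/8}(1/\gamma))\rceil$. For small $\gamma$, this lies in the range of (ii), and $\log^8K=O(\log(1/\gamma))$.

	For (iii), take $K=\lceil\gamma^{-\beta}\rceil$ and $h=\lfloor(2\cdot10^6\beta)^{-1/3}\rfloor\geq1$. For small $\gamma$, we have $16\leq K\leq\gamma^{-2\beta}$, and Assumption~\ref{as:tuning} holds. Since $1/h=O(\beta^{1/3})$, we obtain $K^{27/h}\leq\gamma^{-O(\beta^{4/3})}$. For fixed $\beta$ and small $\gamma$, the factor $h^6\log^2K$ in the exponent and the polynomial in $1/\gamma$ are absorbed by increasing $C$.
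\end{proof}

\begin{lemma}\label{lemma:uniform}
	Let $n=\lceil T_1^4/\eta\rceil$. There is a class $\mathcal F$, not depending on the sample or its size, that contains every possible output $\hat f$ and has the following property. For an i.i.d.\ sample of size at least $\poly(d,h,n,\tau,1/\varepsilon,\log(1/\delta))$, with probability at least $1-\delta$ the empirical error of every $f\in\mathcal F$ is within $\varepsilon$ of $\Risk(f)$.
\end{lemma}

\begin{proof}
	By (\ref{eq:cell}), a cell is determined by the $n$ raw sets at scale $T_1$ and by $2(h+1)$ pairs of subsets of $\{1,\dots,n\}$, namely the sets $I$ and $\bigcup_{b\in\Theta}P_{b,s}$. The raw sets determine which points are crowded. The guides and the discarding step affect only the choice of the subsets. Let $\mathcal G^*$ contain all sets obtained in this way when the vectors $\Psi z_a$ are replaced by arbitrary vectors of $\R^d$ and the pairs of subsets are arbitrary. Let $\mathcal F$ consist of the functions $x\mapsto\sum_{t<\tau}\langle v_t,x\rangle\one_{G_t}(x)$ with $v_t\in\R^d$ and $G_t\in\mathcal G^*$.

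	By Sauer's lemma, halfspaces in $\R^k$ have at most $(m+1)^{k+1}$ traces on $m$ points. A raw set is a union of two halfspaces, so $\mathcal G^*$ has at most $(m+1)^{2(d+1)n}2^{4(h+1)n}$ traces. Once the traces of $G_0,\dots,G_{\tau-1}$ are fixed, $\sign(f)$ is a halfspace applied to $m$ fixed points of $\R^{d\tau}$. The maximal number $\Pi(m)$ of sign patterns of $\mathcal F$ on $m$ points therefore satisfies
	\begin{equation*}
		\log\Pi(m)=O\left(\tau n(d+h)\log(m+1)\right).
	\end{equation*}
	The Vapnik--Chervonenkis inequality, as given in \cite{devroye1996}, Theorem 12.5, bounds by $8\Pi(m)e^{-m\varepsilon^2/32}$ the probability that some $f\in\mathcal F$ has empirical and true errors more than $\varepsilon$ apart. This is at most $\delta$ for the stated sample sizes.
\end{proof}

\end{document}
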